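\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}

\title{Downstream profile of Prandtl boundary layers in a retarded stream}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the {\em downstream behavior} of steady Prandtl boundary layers
under the outer flow $U=x^m$, $-1/2<m<0$, whose pressure gradient is adverse.
In this range there is a continuum of {\em Falkner--Skan profiles}, all with the
same limit at infinity. We show that the {\em second term} in the expansion of
the inflow at infinity is conserved, and that every layer which does not separate
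converges to a profile with the same second term. No smallness or monotonicity is
assumed. Separation is unavoidable exactly when this term exceeds a critical
value. For $m\ge-1/3$ it determines the limit, and for $m$ near $-1/2$ it does not.
Inflows that equal the outer flow far from the wall must separate when
$-1/3\le m<m_*\approx-0.0904$. For $m$ near $-1/2$ they can stay attached again,
and then they converge to {\em wall jets}.
\end{abstract}

\maketitle

\section{Introduction}

We consider the steady Prandtl system
\begin{equation}\label{eq-prandtl}
\begin{cases}
u\,u_x+v\,u_y=u_{yy}+UU',\qquad u_x+v_y=0, & x>1,\ y>0,\\
u=v=0\ \mbox{ at } y=0,\qquad u\to U\ \mbox{ as } y\to\infty,\\
u(1,y)=u_0(y),
\end{cases}
\end{equation}
with the outer flow $U(x)=x^m$. We ask what the velocity profile looks like as
$x\to\infty$ when the stream is {\em retarded}, that is, when $m<0$.

Oleinik constructed solutions with $u>0$ locally in $x$, and globally when the
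pressure gradient is favorable (see \cite{OS}). The system has the self-similar
solutions $u=x^mf'(\eta)$, where
\[
\eta=\sqrt{\tfrac{1+m}2}\;y\,x^{(m-1)/2},\qquad \beta=\frac{2m}{1+m},
\]
and $f$ solves the Falkner--Skan equation
\begin{equation}\label{eq-fs}
f'''+ff''+\beta\,(1-f'^2)=0,\qquad f(0)=f'(0)=0,\qquad f'(\infty)=1.
\end{equation}
Serrin \cite{Se} proved in 1967 that for $m\ge0$ the layer forgets its inflow and
converges to the Falkner--Skan profile; see also Peletier \cite{Pe}. Rates and
derivative estimates were obtained for $m=0$ by Iyer \cite{I1}, Wang and Zhang
\cite{WZ}, Jia, Lei and Yuan \cite{JLY} and Gao and Zhao \cite{GZ}, and for $m>0$
by Iyer \cite{I2}. For an adverse gradient, the recent rigorous work concerns
finite distances: the onset of separation \cite{DM,SWZ} and reversed flow
\cite{IM}. As far as we know, the nonlinear counterpart of Serrin's theorem for
$m<0$ has remained open. A linearized analysis is given in \cite{CL}.

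One difficulty is that for $m<0$ the limit has too many candidates. Hartree
\cite{Hr} observed that \eqref{eq-fs} then loses uniqueness. The following is
classical (\cite{IK}; see also \cite[Ch.~XIV]{Ha} and \cite{Hs}).
\begin{itemize}
\item[(H)] There is $\beta_*<0$ such that \eqref{eq-fs} has a solution with
$0<f'<1$ on $(0,\infty)$ if and only if $\beta\ge\beta_*$. For $\beta_*<\beta<0$
the values $f''(0)$ of these solutions fill a nondegenerate interval.
\end{itemize}
Numerically $\beta_*\approx-0.1988$, which corresponds to $m_*\approx-0.0904$.
Hartree kept the profile that reaches its limit exponentially fast. The others
reach it algebraically, and their meaning was debated by Goldstein \cite{Go} and
by Brown and Stewartson \cite{BS}. There are also profiles that overshoot the
outer velocity. They were computed in \cite{LL,St} and studied in \cite{HT}.

\medskip
From now on $-1/2<m<0$, and we put
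\[
\gamma:=-2\beta=\frac{-4m}{1+m}\in(0,4).
\]
Note that $m=-1/3$ corresponds to $\gamma=2$. As long as $u>0$ we can use the von
Mises variables in self-similar form,
\[
h=\sqrt{\tfrac{1+m}{2}}\;x^{-(1+m)/2}\int_0^yu\,dy',\qquad
\tau=\tfrac{1+m}2\,\log x,\qquad W(h,\tau)=\frac{u^2}{U^2}.
\]
They turn \eqref{eq-prandtl} into the degenerate diffusion equation
\begin{equation}\label{eq-W}
W_\tau=\sqrt W\,W_{hh}+h\,W_h+\gamma\,(W-1),\qquad W(0,\tau)=0,\qquad W(\cdot,0)=W_0,
\end{equation}
and the distance to the wall is recovered from $\eta=\int_0^hW^{-1/2}\,dh'$.

We call $W$ an {\em unseparated solution} if it is continuous on $[0,\infty)^2$,
bounded on bounded intervals of $\tau$, positive for $h>0$, and solves
\eqref{eq-W} classically for $h,\tau>0$. Every classical solution of
\eqref{eq-prandtl} that exists for all $x\ge1$, is bounded on bounded intervals of
$x$ and has $u>0$ for $y>0$ gives such a $W$. Our only assumptions on the inflow
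are that $W_0$ is Lipschitz, that $W_0(0)=0<W_0(h)$ for $h>0$, and that
\begin{equation}\label{eq-tail}
W_0(h)=1-B\,h^{-\gamma}+o(h^{-\gamma})\qquad\mbox{as } h\to\infty
\end{equation}
for some $B\in\R$. In terms of $u_0$, we have
$B=\lim_{y\to\infty}\big(\frac{1+m}2\big)^{\gamma/2}y^\gamma(1-u_0^2)$. We refer to
$B$ as the {\em tail coefficient}. It is zero for all rapidly decaying inflows.

For $s\ge0$ let $f_s$ be the solution of the differential equation in
\eqref{eq-fs} with $f_s(0)=f_s'(0)=0$ and $f_s''(0)=s$. Define $W_s$ by
$W_s(f_s(\eta))=f_s'(\eta)^2$. (When $s=0$ we write $W_{s=0}$, to distinguish
this profile from the inflow $W_0$.) We begin with the structure of this family.

\begin{thm}\label{thm-ss}
Let $-1/2<m<0$. For every $s\ge0$, $f_s$ solves \eqref{eq-fs} with $f_s'>0$ on
$(0,\infty)$, and $W_s$ is a steady state of \eqref{eq-W} with
\[
W_s(h)=1-\B(s)\,h^{-\gamma}+O(h^{-\gamma-2})\qquad\mbox{as }h\to\infty .
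\]
Moreover:
\begin{itemize}
\item The function $\B$ is real analytic on $[0,\infty)$ and tends to $-\infty$ as
$s\to\infty$. Hence it has a maximum $B_*=B_*(m)$, and it takes each value
$B\le B_*$ at least once and at most finitely many times.
\item If $m\ge-1/3$, then $\B$ is strictly decreasing, and $\B(s)\ge0$ if and only
if $f_s'<1$ everywhere. If $m=-1/3$, then $\B(s)=-(s^2+2)$.
\end{itemize}
\end{thm}

The main result states that these profiles, and nothing else, appear downstream.

\begin{thm}\label{thm-conv}
Let $-1/2<m<0$, and let $W$ be an unseparated solution whose inflow has tail
coefficient $B$. Then:
\begin{itemize}
\item $B\le B_*$.
\item There is $s\ge0$ with $\B(s)=B$ such that $W(\cdot,\tau)\to W_s$ uniformly
on $[0,\infty)$ as $\tau\to\infty$. If $m\ge-1/3$, then $s$ depends only on $B$.
\item If $s>0$, then also $\sup_{y\ge0}|x^{-m}u(x,y)-f_s'(\eta)|\to0$ as
$x\to\infty$.
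\end{itemize}
\end{thm}

Thus every Falkner--Skan profile with $-1/3\le m<0$ and $s\ge 0$ attracts all the
unseparated layers that share its tail coefficient, and Hartree's choice is the
one made by inflows with $B=0$. The bound $B\le B_*$ is sharp, since the profiles
are themselves solutions. Our last theorem provides many other unseparated
solutions, and shows that the picture changes near $m=-1/2$.

\begin{thm}\label{thm-longer}
The following hold.
\begin{itemize}
\item If $-1/2<m<0$ and the inflow satisfies $W_0\ge W_s$ for some $s\ge0$, then
\eqref{eq-W} has an unseparated solution.
\item There is $m_1\in(-1/2,-1/3)$ such that $B_*>\max\{0,\B(0)\}$ for
$-1/2<m<m_1$. For these $m$, each $B\in(\B(0),B_*)$ is the tail coefficient of at
least two profiles.
\end{itemize}
\end{thm}

\begin{cor}\label{cor-window}
Consider inflows with $u_0(y)=1$ for all large $y$.
\begin{itemize}
\item If $m_*<m<0$, some of them have unseparated solutions.
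\item If $-1/3\le m<m_*$, none of them has an unseparated solution.
\item If $-1/2<m<m_1$, some of them have unseparated solutions. Every such
solution converges to a profile that overshoots the outer velocity and approaches
it at a Gaussian rate.
\end{itemize}
\end{cor}

\begin{rem}
The profiles in the last case are wall jets of the kind computed in \cite{LL,St}.
So a stronger deceleration can carry an attached layer where a weaker one cannot.
\end{rem}

Our proofs use several known devices. Comparison with self-similar solutions that
are shifted in the stream function goes back to \cite{Se}. Labelling self-similar
solutions by the second term of their expansion at infinity, and dominating the
data by a large member of the family, is done for the Yamabe flow in \cite{DKS}.
The two-point gradient estimate in Section \ref{sec-inf} is Kruzhkov's method, in
the form of \cite{AC}. Counting intersections with a tangent steady state is a
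standard tool for semilinear equations \cite{DuM,MP}. Here the count can fail both
at the wall and at infinity. We repair it at the wall by a shift, and at infinity
by perturbing the tail coefficient of the steady state.

\medskip
{\noindent\em Further discussion.} We do not treat $m\le-1/2$. At $m=-1/2$ the
outer flow decays at the same rate as Glauert's wall jet \cite{Gl}, and our upper
barriers disappear. We also do not treat inflows for which the limit in
\eqref{eq-tail} fails to exist. When several profiles share a tail coefficient,
we do not describe the boundary between their basins. For a limit with zero wall
shear we prove convergence only in the von Mises variables.

\medskip
The paper is {\em organized} in this way. Section \ref{sec-ss} constructs the
profiles, and Section \ref{sec-asymp} finds their expansion at infinity and proves
Theorem \ref{thm-ss}. Section \ref{sec-inf} shows that the tail coefficient of an
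evolving layer is conserved and provides compactness. Theorem \ref{thm-conv} is
proved in Section \ref{sec-conv}, and Theorem \ref{thm-longer} and Corollary
\ref{cor-window} in Section \ref{sec-longer}.

\section{Self-similar solutions}\label{sec-ss}

We study the steady states of \eqref{eq-W} within the slightly larger family
\begin{equation}\label{eq-V}
\sqrt V\,V''+h\,V'+\gamma\,(V-\delta)=0,
\end{equation}
where $0<\gamma\le4$, $0\le\delta\le1$ and $(\gamma,\delta)\ne(4,0)$. Unless
stated otherwise, $\delta=1$. A {\em solution} is always positive and defined on
its maximal interval $(h_-,h_+)\subset(0,\infty)$. Set $\sigma=\sqrt V$,
$b=\gamma/2$ and
\[
E=\tfrac12V'^2+\gamma\big(\tfrac23\sigma^3-2\delta\sigma\big),\qquad
J=hV'-V+2h^2\sigma,\qquad R=\tfrac12V'+h\sigma .
\]
Differentiating and using \eqref{eq-V}, we find
\begin{equation}\label{eq-id}
E'=-\frac{hV'^2}{\sigma},\qquad
J'=(4-\gamma)\,h\sigma+\frac{\gamma\delta h}{\sigma}>0,\qquad
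R'=\frac{b\delta}{\sigma}+(1-b)\,\sigma .
\end{equation}
The last two are versions of Glauert's integral \cite{Gl} and of the momentum
integral.

\begin{lem}\label{lem-ends}
Let $V$ be a solution and $h_0\in(h_-,h_+)$. Then $V$ and $V'$ are bounded on
$[h_0,h_+)$. If $h_+<\infty$, then $V\to0$ at $h_+$. If $h_->0$, then $V\to0$ or
$V\to\infty$ at $h_-$.
\end{lem}

\begin{proof}
The bounds hold because $E$ is nonincreasing. They give a limit of $V$ at a finite
$h_+$. For $h<h_0$ we have $hV'-V\le J(h_0)$, so $(V+J(h_0))/h$ is nonincreasing.
This gives a limit of $V$ in $[0,\infty]$ at a positive $h_-$. Neither limit can
be finite and positive. Otherwise \eqref{eq-V}, read as a linear equation with
bounded coefficients, would allow us to continue $V$.
\end{proof}

Next we construct the solutions that start at the wall. Let $s\ge0$, with $s>0$ if
$\delta=0$, and let $F$ solve
\begin{equation}\label{eq-F}
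F'''+FF''+b\,(F'^2-\delta)=0,\qquad F(0)=F'(0)=0,\quad F''(0)=s .
\end{equation}
Then $F'>0$ for small $\eta>0$. The relation $V(F(\eta))=F'(\eta)^2$ defines a
solution of \eqref{eq-V} with $V(0)=0$ and $V'(0)=2s$, which we call the {\em wall
solution}. For $\delta=1$ we have $F=f_s$ and $V=W_s$.

\begin{lem}\label{lem-wall}
The wall solution is defined on all of $(0,\infty)$, and
\begin{equation}\label{eq-glauert}
V(h)\ge h\,\big(\sqrt{2s}-\tfrac23h^{3/2}\big)_+^2 .
\end{equation}
It depends continuously on $(s,\gamma,\delta)$ in $C^1_{loc}(0,\infty)$, and
$\sup V$ is locally bounded in these parameters.
\end{lem}

\begin{proof}
We have $J(0)=0$, so $J$ is positive and increasing. If $h_+<\infty$, then $V\to0$
at $h_+$, and $h_+V'$ tends to the positive number $J(h_+)$. This is impossible for
a positive function that tends to zero from the left. Hence $h_+=\infty$.

The inequality $J>0$ says that $(V/h)'>-2\sigma$, or equivalently
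$(\sqrt{V/h}\,)'>-\sqrt h$. Integration gives \eqref{eq-glauert}. The continuity
follows from the regular problem \eqref{eq-F}, and the bound from
$E\le E(0)=2s^2$.
\end{proof}

Since $V$ is bounded and $F'=\sqrt{V(F)}$, the function $F$ exists for all
$\eta\ge0$, with $F'>0$ for $\eta>0$ and $F\to\infty$.

\section{Expansion of the self-similar solutions at infinity}\label{sec-asymp}

\subsection{The tail coefficient}
For a solution $V$ of \eqref{eq-V} we introduce
\[
p=h^\gamma\,(V-\delta),\qquad q=h\,p' .
\]
A direct computation gives
\begin{equation}\label{eq-pq}
p'=\frac qh,\qquad
q'=-\Big(\frac h\sigma-\frac{1+2\gamma}h\Big)\,q-\frac{\gamma(1+\gamma)}h\,p .
\end{equation}

\begin{lem}\label{lem-lin}
Let $H\ge1$. Let $p,q$ be complex-valued solutions of $p'=q/h$, $q'=-Aq+Cp$ on an
interval $[H,H')$, where $\mathrm{Re}\,A\ge ah$ for some $a>0$ and $|C|\le20/h$.
Put $X=|p(H)|+|q(H)|$. Then, for a constant $K_0=K_0(a)$,
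\begin{equation}\label{eq-lin}
|q(h)|\le|q(H)|\,e^{-a(h^2-H^2)/2}+K_0X\,h^{-2},\qquad
|p(h)-p(H)|\le K_0X\,H^{-2}.
\end{equation}
\end{lem}

\begin{proof}
The function $N=|p|+|q|/(ah^2)$ satisfies $N'\le20N/(ah^3)$ almost everywhere.
Hence $|p|\le C(a)X$. The first estimate follows by variation of constants, because
$\int_H^he^{-a(h^2-t^2)/2}\,t^{-1}dt\le C(a)h^{-2}$. The second follows by
integrating $p'=q/h$.
\end{proof}

\begin{prop}\label{prop-tail}
Let $V$ be a solution with $h_+=\infty$. Then the limit $B[V]:=-\lim_{h\to\infty}p$
exists, and
\[
p+B[V]=O(h^{-2}),\qquad q=O(h^{-2}),\qquad V'=O(h^{-\gamma-1}).
\]
If $B[V]=0$, then $V-\delta$ and $V'$ are $O(e^{-ch^2})$ for some $c>0$. For the
wall solutions, $p$ depends continuously on $(s,\gamma,\delta)$ uniformly on
$[1,\infty)$, and so does $B[V]$.
\end{prop}

\begin{proof}
By Lemma \ref{lem-ends}, $V\le M$ for large $h$. So Lemma \ref{lem-lin} applies to
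\eqref{eq-pq} with $a=1/(2\sqrt M)$ as soon as $H^2\ge18\sqrt M$. This gives the
limit and the three estimates. Their constants depend only on $M$, $H$ and $X$, so
the continuity follows from Lemma \ref{lem-wall}.

If $B[V]=0$, we apply the second estimate in \eqref{eq-lin} between $h$ and
$\infty$. It gives $|p|\le|q|$ for large $h$. Then $|q|'\le(-ah+20/h)|q|$, and the
Gaussian decay follows.
\end{proof}

We write $\B(s)=B[W_s]$. The next lemma shows that the tail coefficient is an
analytic function of the Cauchy data and is never locally constant.

\begin{lem}\label{lem-an}
Let $\delta=1$, and let $V$ be a solution with $h_+=\infty$. If $H$ is large enough,
then all Cauchy data at $h=H$ close to those of $V$ give solutions with
$h_+=\infty$. Their tail coefficient is a real analytic function of the data, and
its differential at the data of $V$ is not zero.
\end{lem}

\begin{proof}
Let $P$ bound $|p|$ for large $h$, and let $K_0=K_0(1/2)$. Choose $H\ge6$ so large
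that $|p|\le P$ on $[H,\infty)$ and
\[
|q(H)|\le1,\qquad (P+2)H^{-\gamma}\le\tfrac12,\qquad K_0(P+3)H^{-2}\le\tfrac12 .
\]
Solve \eqref{eq-pq} with $\sigma=(1+\tilde p\,h^{-\gamma})^{1/2}$ and complex data
satisfying $|\tilde p(H)-p(H)|<1$ and $|\tilde q(H)-q(H)|<1$. As long as
$|\tilde p|\le P+2$, we have $|\sigma^2-1|\le1/2$, and therefore
$\mathrm{Re}\,(h/\sigma)-(1+2\gamma)/h\ge h/2$. Lemma \ref{lem-lin} then gives
$|\tilde p-\tilde p(H)|\le1/2$ and a bound on $\tilde q$.

Hence the solution exists for all $h\ge H$, and $\tilde p(h)$ converges as
$h\to\infty$, uniformly with respect to the data. The limit $\tilde p(\infty)$ is
thus a holomorphic function of the data, with
$|\tilde p(\infty)-\tilde p(H)|\le1/2$. By Cauchy's estimate,
$|\partial\tilde p(\infty)/\partial\tilde p(H)-1|\le1/2$ at the data of $V$.
\end{proof}

\subsection{Large wall shear}

\begin{lem}\label{lem-large}
Put $\lambda=s^{1/3}$. For $0<\gamma\le4$ we have
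\begin{equation}\label{eq-in}
W_s(h)\ge\tfrac12\lambda^3h\qquad\mbox{for }0\le h\le\lambda .
\end{equation}
If $\gamma<4$, there is $c>0$ such that for all large $s$
\begin{equation}\label{eq-out}
W_s(h)\ge1+c\,\lambda^{4+\gamma}h^{-\gamma}\qquad\mbox{for }h\ge\lambda .
\end{equation}
\end{lem}

\begin{proof}
The first bound follows from \eqref{eq-glauert}, since $(\sqrt2-2/3)^2>1/2$.

For the second, note that $W_s(h)=\lambda^4V_\delta(h/\lambda)$, where $V_\delta$
is the wall solution with $s=1$ and $\delta=\lambda^{-4}$. For $\delta=0$ the
function $p=h^\gamma V_\delta$ is positive. Its limit is positive as well.
Otherwise $J\to0$ by the Gaussian decay in Proposition \ref{prop-tail}, whereas $J$
is positive and increasing. So $p\ge2c>0$ on $[1,\infty)$ when $\delta=0$. By
continuity $p\ge c$ there for small $\delta$, and this is \eqref{eq-out}.
\end{proof}

\subsection{Ordering of the profiles for $m\ge-1/3$}
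Let $\delta=1$. Since $R=\sigma(\sigma'+h)$, the last formula in \eqref{eq-id}
yields the energy integral
\begin{equation}\label{eq-energy}
\Big(R^2-2b\sigma-\tfrac23(1-b)\sigma^3\Big)'=2bh+2(1-b)\,hV .
\end{equation}
If $h_+=\infty$, then $R^2=h^2V+o(1)$ as $h\to\infty$, by Proposition
\ref{prop-tail}.

\begin{lem}\label{lem-order}
Let $\gamma\le2$ and $h_1\ge0$. Let $V_1,V_2$ be solutions on $(h_1,\infty)$ that
are $C^1$ up to $h_1$, with $V_1(h_1)=V_2(h_1)$ and $R_2(h_1)>R_1(h_1)\ge0$. Then
$V_2>V_1$ on $(h_1,\infty)$ and $B[V_2]<B[V_1]$.
\end{lem}

\begin{proof}
Since $b\le1$, both $R_i$ are increasing, hence positive for $h>h_1$. Put
$\kappa=R_2(h_1)^2-R_1(h_1)^2>0$ and $I(h)=\int_{h_1}^ht\,(V_2-V_1)\,dt$. By
\eqref{eq-energy},
\begin{equation}\label{eq-diff}
R_2^2-R_1^2=\kappa+2b(\sigma_2-\sigma_1)+\tfrac23(1-b)(\sigma_2^3-\sigma_1^3)+2(1-b)I .
\end{equation}
We have $V_2>V_1$ just to the right of $h_1$. At a first later point where
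$V_1=V_2$, \eqref{eq-diff} would give $R_2>R_1$, that is $V_2'>V_1'$. This is
impossible, so $V_2>V_1$ on $(h_1,\infty)$.

Letting $h\to\infty$ in \eqref{eq-diff}, we obtain
\[
hI'=h^2(V_2-V_1)\ge\kappa/2+(2-\gamma)\,I\qquad\mbox{for large }h .
\]
If $\gamma=2$, the claim follows at once. If $\gamma<2$, then $h^{\gamma-2}I$ is
eventually increasing, so $I\ge c\,h^{2-\gamma}$ with $c>0$. Hence
$V_2-V_1\ge(2-\gamma)\,c\,h^{-\gamma}$ for large $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ss}]
Existence, positivity and the expansion are given by Lemma \ref{lem-wall} and
Proposition \ref{prop-tail}. The Cauchy data of $W_s$ at a point $H>0$ depend
analytically on $s\in[0,\infty)$, by \eqref{eq-F} and the implicit function
theorem. So $\B$ is analytic by Lemma \ref{lem-an}. By \eqref{eq-out},
$\B(s)\le-c\lambda^{4+\gamma}\to-\infty$.

Now let $\gamma\le2$. For $W_s$ we have $R(0)=s$, so $\B$ is strictly decreasing by
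Lemma \ref{lem-order}. If $W_s<1$ everywhere, then $\B(s)\ge0$. Otherwise let $h_1$
be the first point where $W_s=1$. There $W_s'>0$, by uniqueness for \eqref{eq-V}.
Lemma \ref{lem-order} with $V_1\equiv1$ and $V_2=W_s$ gives $\B(s)<0$. Finally, for
$\gamma=2$ the identity \eqref{eq-energy} reads $R^2=s^2+2\sigma+h^2$, so that
$h^2(W_s-1)\to s^2+2$.
\end{proof}

\section{Behavior of evolving layers at infinity}\label{sec-inf}

In this section and the next, $W$ is an unseparated solution with inflow satisfying
\eqref{eq-tail}. By Schauder theory it is smooth for $h,\tau>0$. We use two
elementary facts.

First, if $V$ solves \eqref{eq-V}, then $V(h+e^{-\tau})$ solves the differential
equation in \eqref{eq-W}. This is the invariance of the von Mises equation under
shifts of the stream function. If $\tilde V$ is any positive solution of that
equation, then $D=W-\tilde V$ satisfies
\begin{equation}\label{eq-D}
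D_\tau=\sqrt W\,D_{hh}+hD_h+
\Big(\gamma+\frac{\tilde V_{hh}}{\sqrt W+\sqrt{\tilde V}}\Big)D .
\end{equation}

Second, the maximum principle holds for bounded subsolutions of
$D_\tau=aD_{hh}+hD_h+kD$ on $[H,\infty)\times[0,T]$ when $a\ge0$ and $k$ is
bounded. To see this, subtract $\epsilon e^{\Lambda\tau}(1+h)$ with $\Lambda$
large.

\begin{prop}\label{prop-persist}
There is $K_1\ge1$ such that $W\le K_1$ on $[0,\infty)^2$. Moreover,
\[
h^\gamma\,\big(1-W(h,\tau)\big)\to B\quad\mbox{as }h\to\infty,\qquad
\mbox{uniformly for }\tau\ge0 .
\]
\end{prop}

\begin{proof}
We have $W_0(h)\le1+C(1+h)^{-\gamma}$. By Lemma \ref{lem-large},
$W_0(h)\le W_s(h+1)$ if $s$ is large. Take $\tilde V=W_s(h+e^{-\tau})$. On bounded
intervals of $\tau$ it is bounded below by a positive constant and has a bounded
second derivative. So the maximum principle applies to \eqref{eq-D}, and gives
$W\le\tilde V\le\sup W_s$.

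The function $Z=W-1$ solves $Z_\tau=LZ$, where
$L=\sqrt W\,\partial_h^2+h\,\partial_h+\gamma$. If $h\ge H$ and $H$ is large in
terms of $K_1$, then
\[
|L\,h^{-\gamma}|\le20\sqrt{K_1}\,h^{-\gamma-2},\qquad
L\,h^{-\gamma-1}\le-\tfrac12h^{-\gamma-1}.
\]
Given $\epsilon>0$, set $Z_\pm=-Bh^{-\gamma}\pm(\epsilon h^{-\gamma}+Ch^{-\gamma-1})$.
For $C$ large we have $LZ_+\le0\le LZ_-$ on $h\ge H$. Enlarging $C$, we also have
$Z_-\le Z\le Z_+$ at $h=H$ and, by \eqref{eq-tail}, at $\tau=0$. Hence
$Z_-\le Z\le Z_+$ for all $h\ge H$ and $\tau\ge0$.
\end{proof}

\begin{lem}\label{lem-lip}
The function $W$ is Lipschitz in $h$, uniformly in $\tau$. For each $L>0$ it is
H\"older continuous in $\tau$ with exponent $1/2$, uniformly on
$[0,L]\times[0,\infty)$.
\end{lem}

\begin{proof}
Let $K\ge\max\{7,K_1,\mathrm{Lip}\,W_0\}$ and $\omega(d)=K(2d-d^2)$. On $(0,1]$ we
have $Kd\le\omega\le K$ and $d\omega'\le\omega$, so that
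\begin{equation}\label{eq-omega}
\sqrt\omega\,\omega''+d\,\omega'+\gamma\omega\le\sqrt\omega\,(-2K+5\sqrt K)<0 .
\end{equation}
For $d=|h-k|\le1$ and $\epsilon>0$ consider
\[
\Theta=W(h,\tau)-W(k,\tau)-\omega(d)-\epsilon e^{4\tau}.
\]
It is negative when $\tau=0$, when $d\in\{0,1\}$, when $h=0$, and, by Proposition
\ref{prop-persist}, when $h$ is large. Suppose that it vanishes for a first time,
at a point $(h,k,\tau)$. There $\Theta_\tau\ge0$, $W(h,\tau)\ge\omega(d)$ and
$W_{hh}(h,\tau)\le\omega''$.

If $k>0$, we also have $W_{hh}(k,\tau)\ge-\omega''$ and
$hW_h(h,\tau)-kW_h(k,\tau)=d\omega'$. If $k=0$, then $W(k,\cdot)\equiv0$ and
$hW_h(h,\tau)=d\omega'$. In both cases \eqref{eq-W} and \eqref{eq-omega} give
\[
\Theta_\tau\le\sqrt\omega\,\omega''+d\omega'+\gamma\omega
+(\gamma-4)\,\epsilon e^{4\tau}<0,
\]
a contradiction. Letting $\epsilon\to0$, we conclude that $|W_h|\le2K$.

It follows that $W_\tau-\sqrt W\,W_{hh}$ is bounded for $h\le L+1$. Fix $h_0\le L$,
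$\tau_0\ge0$ and $\epsilon\in(0,1]$. For $C=C(K,L)$, the functions
\[
W(h_0,\tau_0)\pm\big(\epsilon+K^2(h-h_0)^2/\epsilon+C(\tau-\tau_0)/\epsilon\big)
\]
are upper and lower barriers on $[0,L+1]\times[\tau_0,\infty)$. Evaluating at
$h=h_0$ and optimizing in $\epsilon$ gives the H\"older estimate.
\end{proof}

\section{Downstream profile of unseparated layers}\label{sec-conv}

By the previous section, every sequence $\tau_k\to\infty$ has a subsequence along
which $W(h,\tau_k+\tau)$ converges to a function $W^\infty(h,\tau)\ge0$, uniformly
for $h\ge0$ and $\tau$ in compact subsets of $\R$. Where $W^\infty>0$, Schauder
estimates show that the convergence is locally smooth and that $W^\infty$ solves
the equation. We have no positive lower bound at this stage, and we will not need
one.

\subsection{The limits are stationary}
We use Angenent's theorem \cite{An} in the following form. Let $D$ solve a linear,
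uniformly parabolic equation with smooth coefficients on a rectangle
$[h_1,h_2]\times[t_1,t_2]$, and suppose that $D\ne0$ on $h=h_1$ and $h=h_2$. Then
for $t>t_1$ the number of zeros of $D(\cdot,t)$ is finite and nonincreasing, and it
drops strictly across any time at which $D$ has a multiple zero.

\begin{prop}\label{prop-stat}
The limit $W^\infty$ does not depend on $\tau$.
\end{prop}

\begin{proof}
By continuity it is enough to show that $W^\infty_\tau=0$ wherever $W^\infty>0$.
Suppose that $W^\infty>0$ and $W^\infty_\tau\ne0$ at a point. After shifting the
$\tau_k$, we may call this point $(h_0,0)$.

\smallskip
{\em Step 1: a tangent steady state.} Let $V$ solve \eqref{eq-V} with the same value
and slope at $h_0$ as $W^\infty(\cdot,0)$. At $(h_0,0)$ the difference
$D^\infty=W^\infty-V$ satisfies
\[
D^\infty=D^\infty_h=0,\qquad D^\infty_\tau=\sqrt V\,D^\infty_{hh}\ne0 .
\]
Let $\varsigma$ be the sign of $D^\infty_\tau(h_0,0)$. We can choose a small closed
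interval $I$ centered at $h_0$, and then a small $\theta>0$, such that
\begin{equation}\label{eq-fold}
\varsigma D^\infty>0\ \mbox{ on }\big(\partial I\times[-\theta,\theta]\big)\cup
\big(I\times\{\theta\}\big),\qquad \varsigma D^\infty(h_0,-\theta)<0 .
\end{equation}
These inequalities survive a small uniform change of $V$ on $I$. By Lemma
\ref{lem-an} and continuous dependence, we may therefore replace $V$ by a nearby
solution for which \eqref{eq-fold} still holds and
\begin{equation}\label{eq-generic}
\mbox{either}\quad h_+<\infty,\qquad\mbox{or}\quad h_+=\infty\ \mbox{ and }\ B[V]\ne B .
\end{equation}

{\em Step 2: the number of intersections is finite.} Put $\tilde V=V(h)$ if $h_->0$,
and $\tilde V=V(h+e^{-\tau})$ if $h_-=0$. For large $\tau$ consider $D=W-\tilde V$
on the interval of $h>0$ where $\tilde V$ is defined. We claim that $D\ne0$ near
both ends of this interval, locally uniformly in $\tau$.
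\begin{itemize}
\item If $h_->0$, then $V\to0$ or $V\to\infty$ at $h_-$ by Lemma \ref{lem-ends},
while $W$ is positive and finite there.
\item If $h_-=0$, then $W(0,\tau)=0<\tilde V(0,\tau)$.
\item If $h_+<\infty$, then $\tilde V\to0$ at the right end, while $W>0$ there.
\item If $h_+=\infty$, then $h^\gamma D\to B[V]-B\ne0$, by Propositions
\ref{prop-tail} and \ref{prop-persist} and by \eqref{eq-generic}.
\end{itemize}
So, locally in $\tau$, all zeros of $D$ lie inside a fixed compact interval on
which $W$ and $\tilde V$ are positive and smooth. Angenent's theorem applies to
\eqref{eq-D} there. Hence for large $\tau$ the number of zeros of $D(\cdot,\tau)$
is finite and nonincreasing, and it is eventually constant. In particular $D$ has
no multiple zeros for large $\tau$.

\smallskip
{\em Step 3: contradiction.} On $I\times[-\theta,\theta]$ the functions
$D(h,\tau_k+\tau)$ converge uniformly to $D^\infty$. So they satisfy
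\eqref{eq-fold} for large $k$. At the last time in $[\tau_k-\theta,\tau_k+\theta]$
at which $\min_I\varsigma D\le0$, this minimum equals zero and is attained in the
interior of $I$. This is a multiple zero, which contradicts Step 2.
\end{proof}

\subsection{Identification of the limits}

\begin{prop}\label{prop-ident}
We have $W^\infty=W_s$ for some $s\ge0$ with $\B(s)=B$.
\end{prop}

\begin{proof}
Write $V=W^\infty$. It is Lipschitz, vanishes at $0$, and solves \eqref{eq-V} where
it is positive.

We first exclude an interval of zeros. The function $\rho=\sqrt W$ satisfies
\[
\rho_\tau=\tfrac12W_{hh}+h\rho_h+b\,\rho-b/\rho .
\]
Multiply by a nonnegative $\phi\in C_c^\infty(0,\infty)$ and integrate over
$(0,\infty)\times(\tau_k,\tau_k+1)$. After integration by parts, all terms except
the last are bounded independently of $k$. By Fatou's lemma
$\int\phi\,V^{-1/2}\,dh<\infty$. So $V$ does not vanish on any interval.

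By \eqref{eq-V}, $V\ge1$ at any positive local maximum. Choose $d>0$ with $V<1$ on
$[0,d]$. If $V(h_1)=0$ for some $h_1\in(0,d]$, then $V\equiv0$ on $[0,h_1]$, which
we have just excluded. Hence $V>0$ on $(0,d]$.

On this interval $R$ is bounded and $R'=b/\sigma+(1-b)\sigma$. It follows that
$1/\sigma$ is integrable at $0$, and that $s:=R(0+)=V'(0+)/2\ge0$ exists. The
inverse of the function $h\mapsto\int_0^h\sigma^{-1}\,dh'$ then solves \eqref{eq-F}
with $\delta=1$. Thus $V=W_s$ on the first interval of positivity of $V$. Since
$W_s>0$ on $(0,\infty)$, we get $V=W_s$ everywhere. Finally $\B(s)=B$ by the
uniformity in Proposition \ref{prop-persist}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-conv}]
The orbit $\tau\mapsto W(\cdot,\tau)$ is continuous and precompact in the uniform
norm. So its set of limit points is nonempty and connected. By Proposition
\ref{prop-ident} this set lies in $\{W_s:\B(s)=B\}$, which is finite by Theorem
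\ref{thm-ss}. Hence $B\le B_*$, and $W(\cdot,\tau)$ converges to a single $W_s$.
For $m\ge-1/3$, $s$ is unique because $\B$ is strictly decreasing.

Assume now that $s>0$. To return to the variable $y$ we need a lower bound at the
wall. Choose $d_0\le1/8$ such that $W_s>9h^{4/3}$ on $(0,d_0]$. Then choose $\tau_1$
such that $W>9h^{4/3}$ on $[d_0/2,d_0]$ for all $\tau\ge\tau_1$. For small
$\epsilon>0$ set
\[
\xi(\tau)=\epsilon+\big(d_0/2-(\tau-\tau_1)\big)_+,\qquad
\underline W=9\,(h-\xi(\tau))^{4/3}.
\]
In the region $\xi(\tau)<h\le d_0$, $\tau\ge\tau_1$, we have, also for one-sided
derivatives in $\tau$,
\[
\underline W_\tau\le12\,d_0^{1/3}\le6,\qquad
\sqrt{\underline W}\,\underline W_{hh}+h\underline W_h+\gamma(\underline W-1)\ge12-4 .
\]
So $\underline W$ is a strict subsolution. On the parabolic boundary of this region
$W>\underline W$; on $h=\xi(\tau)$ this holds because $W$ is unseparated. There can
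be no first point of contact, so $W>\underline W$ throughout. Letting
$\epsilon\to0$ gives
\[
W\ge9h^{4/3}\qquad\mbox{for }0\le h\le d_0,\ \ \tau\ge\tau_1+1 .
\]

By dominated convergence, $\eta(h,\tau)=\int_0^hW^{-1/2}\,dh'$ tends to
$f_s^{-1}(h)$ locally uniformly in $h\ge0$. Hence $x^{-m}u=\sqrt W$ tends to
$f_s'(\eta)$ locally uniformly in $\eta\ge0$. For large $\eta$ both functions are
uniformly close to $1$, by Proposition \ref{prop-persist}. This finishes the proof.
\end{proof}

\section{Layers that stay attached beyond the classical limit}\label{sec-longer}

The second part of Theorem \ref{thm-longer} comes from the endpoint $\gamma=4$,
where $\B$ behaves in the opposite way for large shear.

\begin{lem}\label{lem-four}
If $\gamma=4$, then $\B(s)\to+\infty$ as $s\to\infty$.
\end{lem}

\begin{proof}
Let $\sigma=\sqrt{W_s}$ and $\lambda=s^{1/3}\ge10$. By \eqref{eq-id},
$J=4\int_0^ht\,\sigma^{-1}dt$. By Proposition \ref{prop-tail}, $J-2h^2\to-1$ as
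$h\to\infty$. Therefore
\[
\int_0^\infty h\,\Big(1-\frac1\sigma\Big)\,dh=\frac14 .
\]
The bound \eqref{eq-in} gives $\int_0^\lambda h\,\sigma^{-1}dh<1$, and so
\begin{equation}\label{eq-under}
\int_\lambda^\infty h\,\Big(\frac1\sigma-1\Big)\,dh\ge\frac{\lambda^2}2-\frac54>0 .
\end{equation}
Since $W_s(\lambda)>1$, there is a first point $H>\lambda$ with $W_s(H)=1$, and
$W_s'(H)<0$.

To the right of $H$, as long as $W_s<1$, the function $r=hW_s'/(W_s-1)$ satisfies
\[
r'=\frac{r-r^2}h-\frac{h\,(r+4)}\sigma,\qquad r(H+)=+\infty .
\]
At a point where $r=-4-40h^{-2}$ we have $r-r^2\ge-24$ and $\sigma<1$. So at such a
point $r'\ge16/h>80/h^3=(-4-40h^{-2})'$. Consequently $r>-4-40h^{-2}$, which means
that
\[
\big(\log\big[h^4(1-W_s)\big]\big)'>-40\,h^{-3}.
\]
In particular $W_s$ never returns to $1$. Integrating from $h$ to $\infty$ gives
\[
0<1-W_s(h)\le2\,\B(s)\,h^{-4}\qquad\mbox{for }h>H .
\]
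Suppose that $\B(s)\le K$ along a sequence $s\to\infty$. For large $s$ in this
sequence, $1/\sigma-1\le1-W_s\le2Kh^{-4}$ on $(H,\infty)$, while $1/\sigma-1\le0$ on
$(\lambda,H)$. The integral in \eqref{eq-under} is then at most $K\lambda^{-2}$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-longer}]
Let $W_0\ge W_s$. Since $W_0$ is Lipschitz, vanishes at $0$ and satisfies
\eqref{eq-tail}, Lemma \ref{lem-large} gives $s'$ with $W_0\le W_{s'}$. Take
cut-off functions $0\le\chi_k\le1$ that are supported in $(1/k,k)$ and equal to $1$
on $[2/k,k-1]$. Solve the equation on $[1/k,k]$ with lateral data $W_s$ and initial
data $W_s+\chi_k(W_0-W_s)$.

By comparison the solution $W^k$ stays between $W_s$ and $W_{s'}$. So the problem is
uniformly parabolic, and $W^k$ exists for all $\tau\ge0$ by the classical theory
\cite{LSU}. The same two bounds give local H\"older estimates up to $\tau=0$ and
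interior Schauder estimates in $h>0$, independent of $k$. A subsequence converges
to a solution $W$ with initial value $W_0$ and $W_s\le W\le W_{s'}$. These bounds
make $W$ continuous up to the wall, so it is an unseparated solution.

For the second part, use Lemma \ref{lem-four} to fix $s_1$ with
$\B(s_1)>\max\{0,\B(0)\}$ at $\gamma=4$. By Proposition \ref{prop-tail} this
inequality persists for $\gamma<4$ close to $4$, that is, for $-1/2<m<m_1$. For
these $m$ the maximum $B_*$ is attained at some $s_2>0$. Since $\B(s)\to-\infty$,
each value in $(\B(0),B_*)$ is taken both in $(0,s_2)$ and in $(s_2,\infty)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-window}]
These inflows have $B=0$. By Theorem \ref{thm-ss} and (H) we have $m_*>-1/3$, and
$B_*<0$ for $-1/3\le m<m_*$. So the second statement follows from Theorem
\ref{thm-conv}.

If $m_*<m<0$, then (H) and Theorem \ref{thm-ss} give $s>0$ with $\B(s)\ge0$, whence
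$B_*=\B(0)>0$. If $-1/2<m<m_1$, then $B_*>0$ by Theorem \ref{thm-longer}. In both
cases choose $s$ with $\B(s)>0$. Then $W_s<1$ for large $h$, so there are inflows
$W_0\ge W_s$ that equal $1$ for large $h$. They have unseparated solutions by
Theorem \ref{thm-longer}.

By Theorem \ref{thm-conv}, any unseparated solution with $B=0$ converges to a
profile with zero tail coefficient. This profile approaches $1$ at a Gaussian rate,
by Proposition \ref{prop-tail}. If $m<m_1$, then $\beta<\beta_*$, so by (H) the
profile reaches the value $1$ at a finite point. By uniqueness for \eqref{eq-V} it
crosses this value there, and hence it overshoots.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} B. Andrews and J. Clutterbuck, {\em Lipschitz bounds for solutions of
quasilinear parabolic equations in one space variable}, J. Differential Equations
246 (2009).

\bibitem{An} S. Angenent, {\em The zero set of a solution of a parabolic equation},
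J. Reine Angew. Math. 390 (1988), 79--96.

\bibitem{BS} S. N. Brown and K. Stewartson, {\em On similarity solutions of the
boundary-layer equations with algebraic decay}, J. Fluid Mech. 23 (1965).

\bibitem{CL} K. K. Chen and P. A. Libby, {\em Boundary layers with small departures
from the Falkner--Skan profile}, J. Fluid Mech. 33 (1968).

\bibitem{DM} A.-L. Dalibard and N. Masmoudi, {\em Separation for the stationary
Prandtl equation}, Publ. Math. IH\'ES 130 (2019).

\bibitem{DKS} P. Daskalopoulos, J. King and N. Sesum, {\em Extinction profile of
complete non-compact solutions to the Yamabe flow}, Comm. Anal. Geom. 27 (2019).

\bibitem{DuM} Y. Du and H. Matano, {\em Convergence and sharp thresholds for
propagation in nonlinear diffusion problems}, J. Eur. Math. Soc. 12 (2010).

\bibitem{GZ} C. Gao and C. Zhao, {\em Sharp asymptotic behavior of the steady
pressure-free Prandtl system}, arXiv:2504.11870.

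\bibitem{Gl} M. B. Glauert, {\em The wall jet}, J. Fluid Mech. 1 (1956).

\bibitem{Go} S. Goldstein, {\em On backward boundary layers and flow in converging
passages}, J. Fluid Mech. 21 (1965).

\bibitem{Ha} P. Hartman, {\em Ordinary Differential Equations}, Wiley, 1964.

\bibitem{Hr} D. R. Hartree, {\em On an equation occurring in Falkner and Skan's
approximate treatment of the equations of the boundary layer}, Proc. Cambridge
Philos. Soc. 33 (1937).

\bibitem{Hs} S. P. Hastings, {\em Reversed flow solutions of the Falkner--Skan
equation}, SIAM J. Appl. Math. 22 (1972).

\bibitem{HT} S. P. Hastings and W. C. Troy, {\em Oscillatory solutions of the
Falkner--Skan equation for negative $\beta$}, SIAM J. Math. Anal. 18 (1987).

\bibitem{IK} R. Iglisch and F. Kemnitz, {\em \"Uber die in der Grenzschichttheorie
auftretende Differentialgleichung $f'''+ff''+\beta(1-f'^2)=0$ f\"ur $\beta<0$ bei
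gewissen Absauge- und Ausblasegesetzen}, in: 50 Jahre Grenzschichtforschung,
Vieweg, 1955.

\bibitem{I1} S. Iyer, {\em On global-in-$x$ stability of Blasius profiles}, Arch.
Ration. Mech. Anal. 237 (2020).

\bibitem{I2} S. Iyer, {\em Stability of the favorable Falkner--Skan profiles for the
stationary Prandtl equations}, arXiv:2403.07791.

\bibitem{IM} S. Iyer and N. Masmoudi, {\em Reversal in the stationary Prandtl
equations}, arXiv:2203.02845.

\bibitem{JLY} H. Jia, Z. Lei and C. Yuan, {\em Sharp asymptotic stability of Blasius
profile in the steady Prandtl equation}, arXiv:2408.13747.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, {\em Linear
and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem{LL} P. A. Libby and T. M. Liu, {\em Further solutions of the Falkner--Skan
equation}, AIAA J. 5 (1967).

\bibitem{MP} H. Matano and P. Pol\'a\v cik, {\em Dynamics of nonnegative solutions of
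one-dimensional reaction-diffusion equations with localized initial data. Part I},
Comm. Partial Differential Equations 41 (2016).

\bibitem{OS} O. A. Oleinik and V. N. Samokhin, {\em Mathematical Models in Boundary
Layer Theory}, Chapman \& Hall/CRC, 1999.

\bibitem{Pe} L. A. Peletier, {\em On the asymptotic behavior of velocity profiles in
laminar boundary layers}, Arch. Rational Mech. Anal. 45 (1972).

\bibitem{Se} J. Serrin, {\em Asymptotic behaviour of velocity profiles in the Prandtl
boundary layer theory}, Proc. Roy. Soc. London A 299 (1967), 491--507.

\bibitem{SWZ} W. Shen, Y. Wang and Z. Zhang, {\em Boundary layer separation and local
behavior for the steady Prandtl equation}, Adv. Math. 389 (2021).

\bibitem{St} J. Steinheuer, {\em Similar solutions for the laminar wall jet in a
decelerating outer flow}, AIAA J. 6 (1968).

\bibitem{WZ} Y. Wang and Z. Zhang, {\em Asymptotic behavior of the steady Prandtl
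equation}, arXiv:2109.02848.

\end{thebibliography}

\end{document}
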